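\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{{\bf 1}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cW}{{\cal W}}
\newcommand{\wt}{{\rm wt}\,}
\newcommand{\Res}{{\rm Res}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{$\;\;\;\;\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Simple vertex operator algebras of growth at most one are
$C_{2}$-cofinite or lie in a free boson}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $V$ be a simple, strongly finitely generated vertex operator algebra of
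CFT type whose growth is at most that of one free boson. We prove that if $V$ is
not $C_{2}$-cofinite, then it is a Virasoro algebra, a rank one Heisenberg
algebra, a singlet algebra, or the $\Z_{2}$-orbifold of one of the last two.
Nothing is assumed about unitarity, the central charge or the modules of $V$.
\end{abstract}

\section{Introduction}

Etingof and Kazhdan [EK] call a vertex algebra $V$ nondegenerate if the series
$$Y(v^{(1)},z_{1})\cdots Y(v^{(k)},z_{k})\one$$
satisfy no linear relations over $\C((z_{1},\dots,z_{k}))$ beyond
multilinearity. Li [Li2] proved that simple vertex operator algebras have this
property. A simple vertex operator algebra therefore cannot be very small, and
one may ask which are the smallest. We measure size by the {\em growth}
$$g(V)=\limsup_{n\to\infty}\frac{3}{2\pi^{2}n}\left(\log\dim V_{\le n}\right)^{2},$$
which is $r$ for $r$ free bosons. For strongly rational vertex operator algebras
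it is the effective central charge of [DM3].

If $g(V)<1$, the conformal vector generates a minimal model; see [DZ] for the
classification in the rational case with $c=g(V)$. The first hard case is
$g(V)=1$. Rational theories with $c=g(V)=1$ have been studied since [Ki], notably
in [DJ], and they were recently classified in [GR] and [Xs]. Conformal nets with
$c=1$ were classified in [C] and [Xf] under a condition on their
decomposition over the Virasoro algebra. These works depend on modular invariance
or on unitarity. Neither is available for a general vertex operator
algebra that is not $C_{2}$-cofinite. For example, the singlet algebras $M_{p}$,
$p\ge2$, of logarithmic conformal field theory ([Ka], [A]) have growth one, but
they are not unitary and their characters are not modular.

In this paper we settle the case that is not $C_{2}$-cofinite, for all central
charges. We show (Theorem \ref{tmain}) that a simple, strongly finitely generated
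vertex operator algebra of CFT type with $g(V)\le1$ is either $C_{2}$-cofinite or
one of
$$L(c,0),\qquad H_{\kappa},\qquad M_{p}\ \ (p\ge2),\qquad M_{p}^{+}\ \ (p\ge1).$$
Here $H_{\kappa}$ is the rank one Heisenberg algebra with central charge
$1-12\kappa^{2}$, $M_{1}=H_{0}$, and $M_{p}^{+}$ is the $\Z_{2}$-orbifold of
$M_{p}$. Thus a bound on growth alone produces a free field realization. The
$C_{2}$-cofinite algebras are not classified here.

The proof has three steps. We first use the graded vertex algebra that Dong, Gao,
Ren and Zhu [DGRZ] attach to a point of the associated variety. An effective form
of nondegeneracy shows that this algebra is one free boson, so that $V$ embeds in
a completion of the Heisenberg algebra. Next we use the embedding to let $V$ act on a Virasoro Verma module with
transcendental lowest weight, and we specialize that weight to zero. If $V_{1}=0$, an
integrality argument in degree one shows that $V$ is a quotient of the
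specialized module. Finally, the theory of Feigin and Fuchs [FF] removes the
completion, and a second use of nondegeneracy determines $V$.

Several of the tools are borrowed. The idea of comparing the character of $V$ with
that of the algebra at a point, in order to exclude extra oscillators, is from [DGRZ]. A
comparison between the degree of a determinant and its order of vanishing, like
the one in Lemma \ref{leffective}, appears in [CP, Appendix C]. The final use of
nondegeneracy follows the quantum Galois theory of [DM1], [DM2]; for $p=1$ compare [DG].

\section{The main result}

We work over $\C$, with vertex operator algebras in the sense of [FLM] and [FHL].
We write $Y(a,z)=\sum_{n}a_{n}z^{-n-1}$ and $Da=a_{-2}\one$, and we set
$\N=\{0,1,2,\dots\}$. A {\em word of length $l$} in a set $S$ of vectors is a vector
$a^{1}_{n_{1}}\cdots a^{l}_{n_{l}}\one$ with $a^{i}\in S$ and $n_{i}\in\Z$. The number
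of partitions of $n$ is $P(n)$. We shall use the fact ([DM1]) that the submodule
generated by a vector $w$ in a module is spanned by the vectors $a_{n}w$.

\begin{de}
{\em A vertex operator algebra $V$ is of {\em CFT type} if
$V=\bigoplus_{n\ge0}V_{n}$ and $V_{0}=\C\one$. It is {\em strongly finitely
generated} if it is spanned by the words, with all $n_{i}<0$, in some finite set.
Set $R(V)=V/C_{2}(V)$, where $C_{2}(V)$ is spanned by all $a_{-2}b$. This is a graded
commutative algebra under $a_{-1}b$, and $V$ is {\em $C_{2}$-cofinite} if
$\dim R(V)<\infty$. A {\em point} of $V$ is an algebra homomorphism
$\xi:R(V)\to\C$, regarded as a functional on $V$. It is {\em nontrivial} if
$\xi(V_{n})\ne0$ for some $n>0$.}
\end{de}

If $V$ is strongly finitely generated and of CFT type, then $R(V)$ is finitely
generated. By the Nullstellensatz, $V$ then has a nontrivial point exactly when it is
not $C_{2}$-cofinite.

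Let $H=\bigoplus_{n\ge0}H(n)=\C[J_{-1},J_{-2},\dots]\one$ be the Heisenberg vertex
algebra generated by $J\in H(1)$, with $[J_{m},J_{n}]=m\delta_{m+n,0}$. For
$\kappa\in\C$ the vector
$$\omega_{\kappa}=\tfrac12J_{-1}J+\kappa DJ$$
is a conformal vector of central charge $1-12\kappa^{2}$. It makes $H$ into a
vertex operator algebra $H_{\kappa}$, with Virasoro operators $L_{\kappa}(m)$. The map
$J\mapsto-J$ identifies $H_{\kappa}$ with $H_{-\kappa}$. We write $M(c,h)$ and
$L(c,h)$ for the Verma and irreducible modules of the Virasoro algebra.

The following facts about the triplet algebra $\cW_{p}$ are proved in [AM] and [ALM]. For $p=1$,
$\cW_{1}$ is the lattice algebra of type $A_{1}$ (see [DG]).

\begin{prop}\label{ptriplet}
For an integer $p\ge1$ put $c_{p}=13-6p-6/p$ and $h_{n}=n(np+p-1)$. The vertex operator
algebra $\cW_{p}$ is simple, $PSL_{2}(\C)$ acts on it by automorphisms, and
$$\cW_{p}=\bigoplus_{n\ge0}E_{n}\otimes L(c_{p},h_{n}),$$
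where $E_{n}$ is the irreducible representation of dimension $2n+1$. The fixed
point subalgebra $M_{p}=\bigoplus_{n\ge0}L(c_{p},h_{n})$ of a maximal torus is a
subalgebra of $H_{\kappa}$ with the same conformal vector, where
$1-12\kappa^{2}=c_{p}$.
\end{prop}

We denote by $M_{p}^{+}=\bigoplus_{n\ {\rm even}}L(c_{p},h_{n})$ the fixed point subalgebra
of the normalizer of the torus.

Consider a Virasoro module of central charge $c$ that is a sum of
finite-dimensional $L(0)$-eigenspaces with eigenvalues in $\N$. Its character is
uniquely a sum of characters of modules $L(c,h)$. We call these $h$ its {\em
constituents}. Their multiplicities are nonnegative and additive in exact
sequences. The next proposition collects results of Kac and of Feigin and Fuchs
(see [FF], [IK], and also [AF] for (d)).

\begin{prop}\label{pff}
Write $c=13-6\tau-6\tau^{-1}$ and
$h_{k,l}=\big((k\tau-l)^{2}-(\tau-1)^{2}\big)/4\tau$.

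(a) $M(c,h)$ is reducible if and only if $h=h_{k,l}$ for some integers $k,l\ge1$.

(b) The universal Virasoro vertex operator algebra $M(c,0)/M(c,1)$ is reducible if
and only if $\tau$ is a quotient of two coprime integers $\ge2$. We then call $c$
minimal.

(c) Each constituent of $M(c,0)$ has multiplicity one. If $c=c_{p}$, each
constituent is of the form $h_{n}$ or $h_{n}+2n+1$ with $n\in\N$.

(d) Let $S_{k,l}=L(-1)^{kl}+\cdots$ give the singular vector of level $kl$ in
$M(c,h_{k,l})$. Let $\bar S_{k,l}\in\C[X_{1},X_{2}]$ be its image under
$L(-1)\mapsto X_{1}$, $L(-2)\mapsto X_{2}$ and $L(-m)\mapsto0$ for $m\ge3$. Then
$$\bar S_{k,l}^{\,2}=\prod_{i=0}^{k-1}\prod_{j=0}^{l-1}
\left(X_{1}^{2}-\tau^{-1}\big((k-1-2i)\tau-(l-1-2j)\big)^{2}X_{2}\right).$$
\end{prop}

{\em For the rest of the paper $V$ is a simple, strongly finitely generated vertex
operator algebra of CFT type, with conformal vector $\omega$ and central charge $c$.}
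The following result is due to Dong, Gao, Ren and Zhu [DGRZ, Theorem 4 and Section 3]:

\begin{prop}\label{pdgrz}
For each point $\xi$ of $V$ there is a decreasing filtration $G^{d}$,
$d\in\frac12\Z$, of $V$ with the following properties.

(a) $G^{0}=V$, $G^{1/2}=\ker\xi$, $\bigcap_{d}G^{d}=0$, and
$(G^{d})_{n}G^{e}\subset G^{d+e-n-1}$.

(b) If $\xi(a)=0$ and $\xi(a_{0}V)=0$, then $a\in G^{1}$.

(c) The graded vertex algebra $\cA=\bigoplus_{d\ge0}\cA(d)$, where
$\cA(d)=G^{d}/G^{d+1/2}$, is irreducible as a module over itself.
\end{prop}

We begin with an effective form of nondegeneracy. For a vector $a\notin\C\one$ in a
nondegenerate vertex algebra, the $2^{k}$ series $\prod_{i\in I}Y(a,z_{i})\one$,
$I\subset\{1,\dots,k\}$, are independent. We show that at least half of this
independence is visible in degrees $O(k^{2})$.

\begin{lem}\label{leffective}
Let $W=\bigoplus_{e\in\frac12\N}W(e)$ be a graded vertex algebra with
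$W(0)=\C\one$. Let $a\in W(\alpha)$ and $b\in W(\beta)$, where $0<\alpha,\beta\le d$,
$N=\alpha+\beta\in\Z$ and $b_{N-1}a=\one$. Then for every $k\ge1$, the words in $a$ of
length $\le k$ and degree $\le4dk^{2}$ span a space of dimension at least $2^{k-1}$.
\end{lem}

\pf Let $\varepsilon:W\to\C$ be the projection onto $W(0)$. For
$I,I'\subset\{1,\dots,k\}$ put
$$F_{I'I}(y,z)=\varepsilon\Big(\prod_{j\in I'}Y(b,y_{j})\prod_{i\in I}Y(a,z_{i})\one\Big).$$
By locality this is the expansion of a rational function that does not depend on
the order of the factors. The function is homogeneous of degree
$-\alpha|I|-\beta|I'|$. Its poles lie on the diagonals, and the pole along
$y_{j}=z_{i}$ has order at most $N$. Let $F$ be the $2^{k}\times2^{k}$ matrix with
these entries.

Put $y_{i}=z_{i}+u$ and let $u\to0$. Then $F_{I'I}=O(u^{-N|I\cap I'|})$. Since
$b_{N-1}a=\one$, we also have $F_{II}=u^{-N|I|}(1+O(u))$. The diagonal term of
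$\det F$ is therefore more singular than all the others, so $\det F\ne0$. Fix
distinct nonzero complex numbers $y_{1},\dots,y_{k},z_{1},\dots,z_{k}$ with
$\det F(y,z)\ne0$.

Let $\psi_{I,e}$ be the value at $z$ of the degree $e$ component of
$\prod_{i\in I}Y(a,z_{i})\one$. It is a combination of words in $a$ of length $|I|$ and
degree $e$. Let $\varphi_{I'}(w)$ be the value at $y$ of the rational function
$\varepsilon(\prod_{j\in I'}Y(b,y_{j})w)$. Near $u=0$ we have
\begin{equation}\label{eexpand}
\tilde F_{I'I}(u):=u^{2\alpha|I|}F_{I'I}(y,u^{2}z)
=\sum_{e\in\frac12\N}u^{2e}\varphi_{I'}(\psi_{I,e}).
\end{equation}
Thus $\tilde F$ is regular at $0$. By homogeneity
$\tilde F_{I'I}(u)=u^{-2\beta|I'|}F_{I'I}(u^{-2}y,z)$, so the same argument with $a$
and $b$ exchanged shows that $\tilde F$ is regular at $\infty$. Hence
$\prod_{i,j}(y_{j}-u^{2}z_{i})^{N}\tilde F(u)$ is a matrix of polynomials of degree at
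most $m=4dk^{2}$. Its determinant is nonzero at $u=1$. It follows that $\det\tilde F$
vanishes at $0$ to order at most $2^{k}m$.

Let $\rho$ be the dimension of the span of the $\psi_{I,e}$ with $e\le m$. By
(\ref{eexpand}), $\tilde F$ is congruent modulo $u^{2m}$ to a matrix of rank at most
$\rho$. So $\det\tilde F$ vanishes to order at least $2m(2^{k}-\rho)$. The two bounds
give $\rho\ge2^{k-1}$. \epf

\begin{lem}\label{lgrowth}
Let $\cA$ be as in Proposition \ref{pdgrz}, let $S$ be a finite set of homogeneous
vectors of $\cA$, and let $\alpha,\beta>0$. Suppose that as $n\to\infty$, the words in
$S$ of length $\le2n^{2/3}$ and degree $\le\alpha n$ span a space of dimension at least
$\exp\big((\beta+o(1))\pi\sqrt{2n/3}\big)$. Then $g(V)\ge\beta^{2}/\alpha$.
\end{lem}

\pf Lift the vectors of $S$ to $V$, and choose $h$ so that the lifts lie in
$V_{\le h}$. A word of length $l$ and degree $e$ then lifts to a word in
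$G^{e}\cap V_{\le e+hl}$. Linearly independent words have linearly independent
lifts. So the given bound is a lower bound for $\dim V_{\le\alpha n+2hn^{2/3}}$. \epf

We shall apply this lemma together with the following count. At most
$nP(\lfloor n-n^{2/3}\rfloor)$ partitions of $n$ have more than $n^{2/3}$ parts. By the
Hardy--Ramanujan formula this is $o(P(n))$. Hence
\begin{equation}\label{ecount}
\#\{\mbox{partitions of $n$ with at most $n^{2/3}$ parts}\}
=\exp\big((1+o(1))\pi\sqrt{2n/3}\big).
\end{equation}

Let $A(V)$ be Zhu's algebra [Z]. Our first result is:

\begin{prop}\label{pboson}
(a) If $g(V)<2$, then $\xi(\omega)\ne0$ for every nontrivial point $\xi$, and $A(V)$ is a
finite module over the subalgebra generated by the class of $\omega$.

(b) Let $g(V)\le1$, let $\xi$ be a nontrivial point, and choose $s$ with
$s^{2}=2\xi(\omega)$. Then $x=\omega-\xi(\omega)\one$ lies in $G^{1}$, and there is
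an isomorphism of graded vertex algebras $\cA\cong H$ sending the class of $x$ to $sJ$.
\end{prop}

\pf Assume that $g(V)<2$ and let $\xi$ be a nontrivial point. A bar denotes a class in $\cA$.

Claim 1: $\ker\xi=G^{1}$.

Suppose that $\xi(a_{0}b)\ne0$ for some $a,b$. We may take $a,b\in\ker\xi$. Then
$\bar a,\bar b\in\cA(1/2)$ and $\bar a_{0}\bar b\in\C^{\times}\one$. Skew-symmetry gives
$\bar a_{0}\bar a=\bar b_{0}\bar b=0$, and the higher products vanish by degree. So
$\bar a,\bar b$ form a $\beta\gamma$-system, and the monomials in their negative modes
give linearly independent vectors. By (\ref{ecount}) and Lemma \ref{lgrowth} with
$\alpha=\beta=2$ we get $g(V)\ge2$, a contradiction. The claim now follows from
Proposition \ref{pdgrz}(b).

Claim 2: $\xi(\omega)\ne0$.

By Claim 1, $x=\omega-\xi(\omega)\one$ has a class $\bar x\in\cA(1)$. Since $x_{0}=D$ maps
$G^{d}$ into $G^{d+1}$, we have $\bar x_{0}=0$. Choose $f\in V_{n}$ with $n>0$ and
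$\xi(f)\ne0$, and put $y=f-\xi(f)\one\in G^{1}$. As $x_{1}=L(0)$,
$$\bar x_{1}\bar x=2\xi(\omega)\one,\qquad \bar x_{1}\bar y=n\xi(f)\one\ne0.$$
Also $\bar y_{0}\bar y=0$ by skew-symmetry. If $\xi(\omega)=0$, then $\bar x$ and $\bar y$
generate a rank two Heisenberg algebra with nondegenerate form, and again $g(V)\ge2$.
This proves Claim 2.

By Claim 2 and the Nullstellensatz, $R(V)/\omega R(V)$ is finite-dimensional. Since
$R(V)$ is graded, it is finite over $\C[\omega]$. The graded algebra of $A(V)$ for the weight
filtration is a quotient of $R(V)$ [ALY, Proposition 3.3]. This proves (a).

Identify $H$ with the subalgebra of $\cA$ generated by $J=\bar x/s$. We have $J_{0}=0$ on
$\cA$, and $\cA$ is graded with degrees bounded below. By [FLM, Theorem 1.7.3],
$\cA=H\otimes W$, where $W$ is the commutant of $H$.

Claim 3: If $g(V)\le1$, then $W=\C\one$.

Suppose that $a\in W$ is nonzero and homogeneous of positive degree. By Proposition
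\ref{pdgrz}(c), $W$ is an irreducible $W$-module. So there is a homogeneous $b\in W$, necessarily of
positive degree, with $b_{N-1}a=\one$, where $N=\deg a+\deg b$. Fix $\delta>0$ and apply Lemma
\ref{leffective} with $k=\lfloor\delta\sqrt n\rfloor$. Multiply the words it provides by the
words in $J$ counted in (\ref{ecount}). Lemma \ref{lgrowth} gives
$$g(V)\ge\frac{(1+\gamma\delta)^{2}}{1+4d\delta^{2}},\qquad
\mbox{where }\ \gamma=\frac{\log2}{\pi\sqrt{2/3}}.$$
The right side exceeds $1$ for small $\delta$. This proves Claim 3 and (b). \epf

{\em From here up to Theorem \ref{tmain} we assume that $g(V)\le1$ and that $V$ is not
$C_{2}$-cofinite.} We fix a nontrivial point $\xi$, a number $s\ne0$ as above, and
$\kappa$ with $c=1-12\kappa^{2}$.

Put $\hat H=\prod_{n\ge0}H(n)$ and $\hat H_{\ge n}=\prod_{m\ge n}H(m)$. The products $u_{m}v$
extend to $\hat H$, because each of their components is a finite sum. Since $J_{0}=0$, the
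operator $J_{1}$ is a locally nilpotent derivation of $H$. So $e^{sJ_{1}}$ is an automorphism
of $H$, and we set
$$\hat\omega=e^{sJ_{1}}\omega_{\kappa}=\tfrac12s^{2}\one+sJ+\omega_{\kappa}.$$

\begin{prop}\label{pembed}
There is an injective linear map $\iota:V\to\hat H$ such that $\iota(\one)=\one$,
$\iota(\omega)=\hat\omega$ and $\iota(a_{m}b)=\iota(a)_{m}\iota(b)$ for all $a,b,m$. The degree
zero component of $\iota(a)$ is $\xi(a)\one$. Furthermore, the subalgebra of $V$ generated by
$\omega$ is the universal Virasoro algebra.
\end{prop}

\pf Let $U=M(c,0)/M(c,1)$. There are vertex algebra homomorphisms $\phi:U\to V$ and
$\psi:U\to H$ sending the conformal vector to $\omega$ and $\hat\omega$, respectively. Write
$x=\omega-\frac12s^{2}\one$ in $U$ as well. The vectors
$$x_{-m_{1}}\cdots x_{-m_{l}}\one,\qquad m_{1}\ge\cdots\ge m_{l}\ge1,$$
form a basis of $U$. If $\sum m_{i}=n$, then $\phi$ maps this vector into $G^{n}$ and $\psi$
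maps it into $\hat H_{\ge n}$. In both cases its leading term is
$s^{l}J_{-m_{1}}\cdots J_{-m_{l}}\one$. In particular $\phi$ is injective.

Let $U^{n}$ be the span of the basis vectors with $\sum m_{i}\ge n$. By Proposition
\ref{pboson}(b), $\phi$ and $\psi$ induce compatible isomorphisms
$$V/G^{n}\cong U/U^{n}\cong\hat H/\hat H_{\ge n}.$$
Their limit defines $\iota$, which is injective because $\bigcap_{n}G^{n}=0$. We have
$\iota\phi=\psi$, so $\iota$ preserves products on $\phi(U)$. Now $\phi(U)$ is dense in $V$ for
the filtration, and each product is continuous on both sides. Hence $\iota$ preserves all
products. \epf

The Virasoro algebra acts on $\hat H$ by $\hat L(m)=\hat\omega_{m+1}$. For $m\ge-1$,
$$\hat L(m)=sJ_{m+1}+L_{\kappa}(m).$$
We call $v\in\hat H$ {\em primary of weight $h$} if $\hat L(0)v=hv$ and $\hat L(m)v=0$ for $m\ge1$.

\begin{lem}\label{lprimary}
A nonzero primary vector of $\hat H$ has a nonzero component in degree zero. In particular,
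the primary vectors of a given weight form a space of dimension at most one.
\end{lem}

\pf Let $u\in H(n)$ be the lowest nonzero component of a primary vector $v$. For $m\ge1$ the
vector $\hat L(m-1)v$ is a multiple of $v$, and its component in degree $n-m$ is $sJ_{m}u$. So
$J_{m}u=0$ for all $m\ge1$, which forces $n=0$. \epf

It remains to remove the completion. We treat the cases $V_{1}\ne0$ and $V_{1}=0$ separately.

\begin{prop}\label{pcurrent}
If $V_{1}\ne0$, then $V\cong H_{\kappa}$.
\end{prop}

\pf Let $0\ne a\in V_{1}$ and write $\iota(a)=\sum_{n}a^{(n)}$ with $a^{(n)}\in H(n)$. The equation
$L(0)a=a$ reads
$$(n-1)a^{(n)}+sJ_{1}a^{(n+1)}=0\qquad(n\ge0).$$
Suppose that $a^{(1)}=0$. Then $a^{(0)}=0$ and $J_{1}a^{(2)}=0$, so $a^{(2)}=\mu DJ$ for some
$\mu\in\C$. The degree zero component of $\iota(a_{3}a)$ is $-6\mu^{2}\one$, while $a_{3}a=0$ by
weight. Hence $\mu=0$. Then $L(1)a\in\C\one$ has zero constant term and so vanishes. Thus
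$\iota(a)$ is primary, contrary to Lemma \ref{lprimary}. We may therefore normalize $a$ so that
$a^{(1)}=J$. This gives $a_{1}a=\one$.

Skew-symmetry gives $a_{0}\omega=0$. The derivation $a_{0}$ is continuous and vanishes on the
dense subalgebra generated by $\omega$, so $a_{0}=0$. Hence $V$ is the tensor product of the
Heisenberg algebra generated by $a$ with its commutant. Let $v\ne0$ lie in the commutant, and let
$u$ be the lowest nonzero component of $\iota(v)$. From $a_{m}v=0$ we get $J_{m}u=0$ for $m\ge1$, so
$u\in H(0)$ and $\xi(v)\ne0$. The commutant is therefore $\C\one$, and $a$ generates $V$. Finally,
$\omega\in V_{2}$ and $L(0)a=a$ force $\omega=\frac12a_{-1}a+\kappa'Da$ for some $\kappa'$. Comparing
central charges gives $\kappa'=\pm\kappa$. \epf

The next proposition is the key step.

\begin{prop}\label{pverma}
If $V_{1}=0$, then $V$ is a quotient of a $V$-module whose character is $\sum_{m\ge0}P(m)q^{m}$,
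the character of $M(c,0)$.
\end{prop}

\pf We divide the proof into three claims. Put $K=\C((t))$.

Claim 1: $M=\bigoplus_{m\ge0}H(m)\otimes K$ is an $\N$-graded $V$-module over $K$. As a Virasoro module it
is an irreducible Verma module whose lowest weight $\lambda\in K$ is transcendental over $\C$.

On any vertex operator algebra there is an invertible operator $R$ with $R\one=\one$,
$R\omega=\omega-\frac{c}{24}\one$ and
$$RY(a,z)b=Y(e^{zL(0)}Ra,e^{z}-1)Rb$$
([Z]; see [DGRZ, Lemma 2.2]). On an $\N$-graded module, let $a[n]$ be the part of $Y(Ra,1)$ that
lowers degrees by $n$. The substitution $e^{z}-1$ in the residue form of the Jacobi identity turns it into
\begin{align}\label{ejacobi}
&\sum_{j\ge0}(-1)^{j}\binom{r}{j}\big(a[m+r-j]\,b[n+j]-(-1)^{r}b[n+r-j]\,a[m+j]\big)\nonumber\\
&\qquad=\big(\Res_{z}\,e^{mz}(e^{z}-1)^{r}Y(a,z)b\big)[m+n+r]\qquad(m,n,r\in\Z).
\end{align}
Conversely, operators $a[n]$ of degree $-n$ that are linear in $a$ and satisfy (\ref{ejacobi}) and
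$\one[n]=\delta_{n,0}$ define a module. These conditions do not involve the conformal vector.

For $a\in V_{h}$ with $\iota(a)=\sum_{k}a^{(k)}$, put
$$\iota_{t}(a)=\sum_{k\ge0}t^{k-h}a^{(k)}\in H((t)).$$
A comparison of degrees shows that $\iota_{t}(a_{m}b)=\iota_{t}(a)_{m}\iota_{t}(b)$. Let $u[n]$, $u\in H$, be the
operators of the adjoint module of $H_{0}$, and define
$$a[n]=\sum_{k\ge0}t^{k-h}a^{(k)}[n]\quad\mbox{ on }M.$$
The coefficient of each power of $t$ in (\ref{ejacobi}) is a finite sum of instances of (\ref{ejacobi}) for $H$.
So $M$ is a $V$-module. On $M(0)=Kw$, where $w=\one\otimes1$, the operator $L(0)=\omega[0]+c/24$ acts as
$\lambda=\frac12s^{2}t^{-2}+O(t^{-1})$. This is transcendental over $\C$, so no Kac determinant vanishes at
$\lambda$. Hence $w$ generates an irreducible Verma module. It is all of $M$ because $\dim_{K}M(m)=P(m)$.

For homogeneous $v\in V$ put $o(v)=v_{\wt v-1}$, and write $o(v)w=\chi(v)w$. Then $\chi$ induces an algebra
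homomorphism $A(V)\to K$. By Proposition \ref{pboson}(a) its image is finite over $\C[\lambda]$. Localize the
normalization of this image at a maximal ideal containing $\lambda$. We obtain a discrete valuation ring
$\cO\subset K$, with maximal ideal $\mathfrak m$ and residue field $\C$, such that $\chi(V)\subset\cO$ and
$\lambda\in\mathfrak m$. Let $\Lambda$ be the $\cO$-span of all vectors $v_{n}w$. It is graded and stable under
$V$, and $\Lambda(0)=\cO w$.

Claim 2: $\Lambda(m)$ is a free $\cO$-module of rank $P(m)$.

The Virasoro monomials of degree $m$, applied to $w$, span a free submodule $\Lambda'\subset\Lambda(m)$ of rank
$P(m)$. Any Virasoro monomial of degree $-m$ maps $\Lambda(m)$ into $\cO w$. By Cramer's rule,
$\Lambda(m)\subset\Delta^{-1}\Lambda'$, where $\Delta\in\C[\lambda]$ is the nonzero Kac determinant of level $m$.
This proves the claim.

Thus $\bar\Lambda=\Lambda/\mathfrak m\Lambda$ is a $V$-module over $\C$. It is generated by the class $\bar w$ of $w$,
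and its character is $\sum_{m}P(m)q^{m}$.

Claim 3: $o(v)\bar w=0$ for all homogeneous $v$ of positive weight.

Since $V_{1}=0$, the vectors of positive weight are spanned by the vectors $D^{j}v$ with $L(1)v=0$ and $\wt v=h\ge2$.
As $o(Du)=-(\wt u)\,o(u)$, it suffices to treat such $v$. Put $v(n)=v_{h-1+n}$, so that
$$[L(m),v(n)]=\big((h-1)m-n\big)v(m+n)\qquad(m=0,\pm1).$$
These relations give
$$L(1)\,o(v)L(-1)w=\big(2\lambda+h(h-1)\big)\chi(v)w.$$
We have $M(1)=KL(-1)w$ and $L(1)L(-1)w=2\lambda w$. Therefore $o(v)$ acts on $M(1)$ as the scalar
$$\chi(v)+\frac{h(h-1)}{2}\cdot\frac{\chi(v)}{\lambda}.$$
This scalar lies in $\cO$, because $o(v)$ preserves the free rank one module $\Lambda(1)$. Hence
$\chi(v)\in\lambda\cO\subset\mathfrak m$, which proves the claim.

By Claim 3, $\C\bar w\cong V_{0}$ as $A(V)$-modules. By Zhu's correspondence ([Z], [DLM]), the irreducible
quotient of $\bar\Lambda$ is $V$. \epf

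We can now prove the main theorem.

\begin{thm}\label{tmain}
Let $V$ be a simple, strongly finitely generated vertex operator algebra of CFT type with $g(V)\le1$. If $V$ is not
$C_{2}$-cofinite, then it is isomorphic to one of the following:

(1) a Virasoro algebra $L(c,0)$, where $c$ is not minimal;

(2) a Heisenberg algebra $H_{\kappa}$, $\kappa\in\C$;

(3) a singlet algebra $M_{p}$, $p\ge2$;

(4) an orbifold $M_{p}^{+}$, $p\ge1$.

\noindent Conversely, each of these satisfies the hypotheses and is not $C_{2}$-cofinite.
\end{thm}

\pf By Proposition \ref{pcurrent} we may assume that $V_{1}=0$. By Propositions \ref{pverma} and \ref{pff}(c),
each constituent of $V$ is a constituent of $M(c,0)$ and has multiplicity one.

Claim 1: $V$ is a direct sum of irreducible Virasoro modules.

Since $V$ is simple and $V_{1}=0$, it has a nondegenerate symmetric invariant form [Li1]. For this form $L(n)$
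is adjoint to $L(-n)$. Let $X$ be a Virasoro submodule and put $X_{0}=X\cap X^{\perp}$. Then
$X_{0}\subset X_{0}^{\perp}$, and $V/X_{0}^{\perp}$ has the same character as $X_{0}$. A constituent of $X_{0}$
would thus occur twice in $V$. Hence $X_{0}=0$ and $V=X\oplus X^{\perp}$, which proves the claim.

The submodule generated by $\one$ is now irreducible. By Propositions \ref{pembed} and \ref{pff}(b), $c$ is not
minimal. The equation $h_{k,l}=1$ is equivalent to $k\tau-l=\pm(\tau+1)$, and it can hold only when $\tau$ is
a positive rational number. For all other $\tau$ the constituents of $M(c,0)$ are $0$ and $1$, and $V_{1}=0$ gives
$V=L(c,0)$. We are left with the case $\tau=p$ and $c=c_{p}$, where $p$ is a positive integer.

Claim 2: Every constituent of $V$ is one of the $h_{n}$.

If $p=1$, then $h_{n}+2n+1=h_{n+1}$ and there is nothing to prove. Let $p\ge2$. Then $h_{n}+2n+1=h_{k,l}$ with
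$k=2n+2$ and $l=p-1$. Suppose that $v\ne0$ is the lowest weight vector of a summand $L(c,h_{k,l})$ of $V$. Then
$S_{k,l}v=0$, and $\xi(v)\ne0$ by Lemma \ref{lprimary}. For all $u\in V$ we have
$$\xi(L(-2)u)=\xi(\omega)\xi(u),\qquad\xi(L(-m)u)=0\quad\mbox{for $m=1$ and $m\ge3$}.$$
Applying $\xi$ to $S_{k,l}v=0$ therefore gives $\bar S_{k,l}(0,\xi(\omega))=0$. Since $\xi(\omega)\ne0$,
Proposition \ref{pff}(d) yields $(k-1-2i)p=l-1-2j$ for some $0\le i<k$ and $0\le j<l$. The left side is an odd multiple
of $p$, while the right side has absolute value at most $p-2$. This contradiction proves Claim 2.

For each $n$, the subspace $e^{sJ_{1}}M_{p}$ of $\hat H$ contains a nonzero primary vector of weight $h_{n}$, and
this subspace is stable under all $\hat L(m)$. By Lemma \ref{lprimary} and Claims 1 and 2,
$\iota(V)\subset e^{sJ_{1}}M_{p}$. So $e^{-sJ_{1}}\iota$ identifies $V$ with a subalgebra
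$$\bigoplus_{n\in S}e_{n}\otimes L(c_{p},h_{n})$$
of $\cW_{p}$. Here $0\in S\subset\N$, and $e_{n}$ spans the zero weight space of $E_{n}$.

Claim 3: $S$ is $\{0\}$, $2\N$ or $\N$.

Let $m,n\in S$, and let $u_{m},u_{n}$ be lowest weight vectors of $L(c_{p},h_{m})$ and $L(c_{p},h_{n})$. Let
$|m-n|\le k\le m+n$, and let $f:E_{m}\otimes E_{n}\to E_{k}$ be the projection. By Schur's lemma, the component of
$$Y(e\otimes u_{m},z)(e'\otimes u_{n})\qquad(e\in E_{m},\ e'\in E_{n})$$
in $E_{k}\otimes L(c_{p},h_{k})$ equals $f(e\otimes e')\otimes\eta_{k}(z)$, where the series $\eta_{k}(z)$ does not
depend on $e,e'$. The map $Y:\cW_{p}\otimes\cW_{p}\to\cW_{p}((z))$ is injective ([DM1], [Li2]), so $\eta_{k}(z)\ne0$.
When $m+n+k$ is even we have $f(e_{m}\otimes e_{n})\ne0$. This is the classical fact that the Legendre polynomial of
degree $k$ occurs in the product of those of degrees $m$ and $n$. Hence
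$$|m-n|,\ |m-n|+2,\ \dots,\ m+n\ \in S.$$
If $S\ne\{0\}$, taking $m=n>0$ gives $2\in S$. Taking $m=2$ then shows that $S$ contains, with each of its elements,
all natural numbers of the same parity. This proves Claim 3. Thus $V$ is $L(c_{p},0)$, $M_{p}^{+}$ or $M_{p}$.

For the converse, $L(c,0)$, $H_{\kappa}$ and $M_{p}$ are simple and strongly finitely generated (see [A] for $M_{p}$).
The orbifold $M_{p}^{+}$ is simple by [DM1] and strongly finitely generated by [R, Theorem 1.2]. Each algebra in the
list is a subalgebra of some $H_{\kappa}$ with the same conformal vector. So it is of CFT type and has growth at
most one. It is not $C_{2}$-cofinite, because $\omega_{\kappa}$ maps to $J^{2}/2$, which is not nilpotent in
$R(H)=\C[J]$. \epf

A $C_{2}$-cofinite vertex operator algebra has rational central charge [M]. We thus obtain:

\begin{coro}
Let $V$ be a simple, strongly finitely generated vertex operator algebra of CFT type with $g(V)\le1$. If its central
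charge is not rational, then $V$ is $L(c,0)$ or $H_{\kappa}$.$\;\;\;\;\Box$
\end{coro}

For $c=1$ the list consists of the three algebras familiar from the unitary theory, although we have assumed neither
unitarity nor complete reducibility over the Virasoro algebra:

\begin{coro}
Let $V$ be a simple, strongly finitely generated vertex operator algebra of CFT type with $c=1$ and $g(V)\le1$. Then
$V$ is $C_{2}$-cofinite, or it is $L(1,0)$, the Heisenberg algebra $H_{0}$, or the fixed point subalgebra of $H_{0}$
under $J\mapsto-J$.$\;\;\;\;\Box$
\end{coro}

\begin{rem}
{\em For $1<g(V)<2$ our argument gives less. Proposition \ref{pboson}(a) still holds, so $R(V)$ has Krull dimension at
most one. However, the factor $W$ in its proof may be nontrivial, and we do not obtain a classification in this range.}
\end{rem}

\end{document}
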